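\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theoreme}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Local smoothing in convex domains]{Sharp local smoothing for the wave equation on surfaces with strictly convex boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the $L^p$ local smoothing problem, for $p\ge4$ and up to the endpoint regularity, for the Dirichlet wave equation on every compact surface with smooth strictly convex boundary. On short time intervals the sharp loss is $\max\{\frac27-\frac1p,\frac12-\frac2p\}$ derivatives. Hence the gain predicted by Sogge's conjecture holds exactly when $p\ge14/3$, whereas the threshold without boundary is $p=4$. The proof applies variable coefficient local smoothing after a parabolic rescaling at each angle of incidence. The additional loss comes from the failure of the zeros of the Airy function, raised to the power $3/2$, to form an arithmetic progression.
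\end{abstract}
\maketitle

\section{Introduction}

This paper studies how much regularity a wave gains from averaging in time when it is reflected many times by a boundary. Let $\Omega$ be a smooth compact Riemannian surface and let $P=\sqrt{-\Delta}$, with the Dirichlet condition if $\p\Omega\ne\emptyset$. The local smoothing problem asks for which $\sigma$
\begin{equation}\label{main}
\|e^{-itP}f\|_{L^p([0,t_0]\times\Omega)}\le C\|(1+P)^\sigma f\|_{L^p(\Omega)}.
\end{equation}

Without boundary the answer is known. At a fixed time one loses $|\frac12-\frac1p|$ derivatives \cite{SSS}, and Sogge \cite{So} conjectured that $\sigma>\frac12-\frac2p$ suffices in \eqref{main} for $p\ge4$. Mockenhaupt, Seeger and Sogge \cite{MSS} reduced this to a square function inequality for Fourier integral operators with cinematic curvature. Beltran, Hickman and Sogge \cite{BHS} proved the conjecture for $p\ge6$. Gao, Miao and Yang \cite{GMY}, extending \cite{LV}, obtained the sharp variable coefficient square function and local smoothing bounds in $L^3$. The $L^4$ bounds are due to Guth, Wang and Zhang \cite{GWZ} in the plane and to Gao, Liu, Miao and Xi \cite{GLMX} in general. For later work in higher dimensions and for rough coefficients, see \cite{GHLW,OA,RS}.

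Suppose now that $\p\Omega$ is strictly convex, meaning that its geodesic curvature is positive. A ray meeting the boundary at angle $\theta$ is reflected about $1/\theta$ times in unit time, and the propagator is no longer a finite sum of Fourier integral operators. Spectral cluster, dispersive and Strichartz estimates are available in this setting \cite{SS2,BSS,ILP1,ILP2,ILLP}, and fixed time $L^p$ estimates are known outside convex obstacles \cite{SS1}. To our knowledge the sharp exponent in \eqref{main} was not known for any $p>2$, even in the disc.

\begin{theoreme}\label{th1}
Let $\Omega$ be a smooth compact Riemannian surface with nonempty strictly convex boundary, and put
\[
\sigma(p)=\begin{cases}\frac27-\frac1p,&4\le p\le\frac{14}3,\\[3pt] \frac12-\frac2p,&\frac{14}3\le p<\infty.\end{cases}
\]
There is $t_0>0$, depending only on $\Omega$, such that \eqref{main} holds for all $4\le p<\infty$ and $\sigma>\sigma(p)$. If $\sigma<\sigma(p)$, then \eqref{main} fails for every $t_0>0$.
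\end{theoreme}

\begin{remark}
Thus the analogue of Sogge's conjecture is false on every such surface. The critical exponent is $14/3$, and the loss in $L^4$ is $1/28$. We do not treat $\sigma=\sigma(p)$ or long time intervals. For $2<p<4$ our bounds do not meet: interpolation gives \eqref{main} for $\sigma>\frac17(\frac12-\frac1p)$, and Section \ref{s6} shows that $\sigma\ge\frac27-\frac1p$ is still necessary.
\end{remark}

Sobolev embedding in $t$ gives a maximal estimate.

\begin{corollary}
If $4\le p<\infty$ and $\sigma>\sigma(p)+\frac1p$, then
$\|\sup_{0\le t\le t_0}|e^{-itP}f|\|_p\lesssim\|(1+P)^\sigma f\|_p$.
\end{corollary}

Taking $p$ large and using Bernstein's inequality, we see that $e^{-itP}$ has norm $O(\lambda^{1/2+\e})$ on $L^\infty$ at frequency $\lambda$. Interpolation with $L^2$ and duality then show that at a fixed time the boundary causes no additional power loss.

\begin{corollary}
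If $1<p<\infty$, $\sigma>|\frac12-\frac1p|$ and $|t|\le t_0$, then $\|e^{-itP}f\|_p\lesssim\|(1+P)^\sigma f\|_p$.
\end{corollary}

As in \cite{GMY}, which builds on \cite{BHS}, parabolic rescaling turns a narrow angular piece of an operator into a small perturbation of a model with cinematic curvature, so that one uniform estimate serves at all scales. Here the angle is the angle of incidence $\theta$, as in \cite{SS2,ILP1}. A wave of frequency $\lambda$ becomes a wave of frequency $M=\lambda\theta^3$ which is reflected $N=1/\theta$ times. Iterating an estimate for one reflection would be far too costly. We instead apply the $L^4$ theorem of \cite{GLMX} only three times: to pass from the data to a translation invariant model, to evolve the model, and to return to $\Omega$.

The model rests on the normal form of Melrose and Taylor \cite{Me,MT} and on the Airy--Poisson formula of Ivanovici, Lebeau and Planchon \cite{ILP2,ILLP}. The worst case is $N=M^2$, or $\theta^2=\lambda^{-4/7}$. This is the scale at which the reflected waves were found to begin overlapping in \cite{ILP1,ILP2}.

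Section \ref{s2} reduces the upper bound to two rescaled estimates. Section \ref{s3} compares the surface with the model. The two estimates are proved in Sections \ref{s4} and \ref{s5}, and the lower bound in Section \ref{s6}. The parametrix is justified in the Appendix.

\subsection*{Notations}
The symbols $\lesssim$ and $\approx$ have their usual meanings, $\jp z=(1+|z|^2)^{1/2}$, $D=-i\p$ and $\Box=\p_t^2-\Delta$. We fix a small $\e>0$. An error is \emph{negligible} if it is $O(\lambda^{-K})$ for every $K$, relative to the size of the data. We write $a\lessapprox b$ if $a\le C_\e\lambda^{C\e}b$ up to a negligible error, with $C$ independent of $\e$. Finally,
\[
\varpi_N(Z)=\jp{Z/N}^{-20}.
\]

\section{Preliminaries and Reductions}\label{s2}

Our main tool is the following theorem.

\begin{theorem}[\cite{GLMX}]\label{LS}
Let $\mathscr F\in I^{-1/4}(\R^3,\R^2;\mathscr C)$ have compactly supported kernel and satisfy the cinematic curvature condition. If $4\le p<\infty$ and $b$ has frequencies of size $\approx M\gtrsim1$, then
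\[
\|\mathscr Fb\|_p\lesssim_\e M^{\frac12-\frac2p+\e}\|b\|_p .
\]
\end{theorem}

The hypotheses hold if freezing one output variable gives an operator of order zero associated with a local canonical graph, and the output covectors over each point form a cone with one nonvanishing principal curvature. The theorem is proved for quantitative classes of operators; see \cite[\S2.2]{GLMX}. Thus the constant is controlled by the size of the supports, finitely many derivatives of the phase and amplitude, and the lower bounds in these two conditions.

Let $\{\chi_\gamma\}$ be the usual smooth decomposition of the frequencies of size $\approx M$ into $O(M^{1/2})$ sectors of aperture $M^{-1/2}$. We also need a weak form of Smith's invariance theorem \cite{Sm}.

\begin{lemma}\label{inv}
Let $\mathscr T$ be a Fourier integral operator of order zero on $\R^2$, with compactly supported kernel, associated with a local canonical graph. If $b$ has frequencies of size $\approx M$, then
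\[
\sup_\gamma\|\chi_\gamma(D)\mathscr Tb\|_\infty\lesssim_\e M^\e\sup_\gamma\|\chi_\gamma(D)b\|_\infty .
\]
\end{lemma}

\begin{proof}
Microlocally, $\mathscr T$ is the composition of a change of variables with an operator $\int e^{i\phi(x,\xi)}a\,\widehat b\,d\xi$, where $\det\phi''_{x\xi}\neq0$. A change of variables also has this form, so it suffices to treat such operators. Each $\mathscr T\chi_\gamma(D)$ is uniformly bounded on $L^\infty$, also for slightly enlarged sectors \cite{SSS}. The kernel of $\chi_{\gamma'}(D)$ is concentrated in a ball of radius $M^{-1/2}$. Integration by parts therefore shows that $\chi_{\gamma'}(D)\mathscr T\chi_\gamma(D)b(x)$ decays rapidly in $M$, unless the direction of $\phi'_x(x,\xi_\gamma)$ is within $M^{\e-1/2}$ of the sector $\gamma'$. Here $\xi_\gamma$ is the centre of $\gamma$. For given $x$ and $\gamma'$, this leaves $O(M^\e)$ sectors $\gamma$.
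\end{proof}

Let $\beta\in C_c^\infty(0,\infty)$. By the Gaussian heat kernel bounds, the operators $\beta(P/\lambda)$ are uniformly bounded on $L^p$. Put $u=\cos(tP)f$, so that $e^{-itP}\beta(P/\lambda)f=2\beta(-D_t/\lambda)u$. For the upper bound it suffices to prove
\begin{equation}\label{dy}
\|\beta(-D_t/\lambda)(\chi_0u)\|_{L^p(\R\times\Omega)}\lessapprox\lambda^{\sigma(p)}\|f\|_p,
\end{equation}
where $\chi_0(t)$ is a cutoff equal to one near $[-t_0,t_0]$. We may assume that $f$ has small support. Embed $\Omega$ in a closed surface $\widetilde\Omega$. By finite propagation speed and Theorem \ref{LS}, only data supported in a small ball $B_\delta$ about a point $x_0\in\p\Omega$ need be considered. We then take $\chi_0$ supported in $|t|<2\delta$.

Use normal coordinates $x=(r,s)$ centred at $x_0$, where $r\ge0$ in $\Omega$ and $s$ is arclength on $r=0$. A distribution which is smooth in $r\geq 0$ is \emph{regular} at a boundary covector if some tangential pseudodifferential operator, elliptic there, makes it smooth up to $r=0$.

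Away from the glancing covectors, $u$ is microlocally a finite sum of half waves on $\widetilde\Omega$ with data $\mathscr T(\mathbf1_\Omega f)$, with $\mathscr T$ as in Lemma \ref{inv}, modulo a smoothing operator. Indeed, by strict convexity a ray through an interior point has finitely many reflections in bounded time, all transversal. If $A$ localizes near this point of the ray, the reflection construction \cite{Ch} writes $\cos(tP)A^*$ and its time derivative as restrictions to $\Omega$ of finite sums of Fourier integral operators. Taking adjoints gives the assertion at interior points. One more reflection gives it at hyperbolic boundary points, and $u$ is regular at elliptic points.

By Theorem \ref{LS}, the part of $u$ outside any fixed neighbourhood of the glancing set therefore satisfies \eqref{dy}. Up to the change $s\mapsto-s$, it remains to treat some neighbourhood of
\[
\Gamma=\{(t,s;-\tau,\tau):\tau>0\}\subset T^*(\R\times\p\Omega).
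\]

\subsection{Normalization of the phase function}
The next result rests on Melrose's equivalence of glancing hypersurfaces \cite{Me}. It is proved in \cite[Chapter 4]{MT}; see also \cite{Zw} and \cite[Theorem 2.1]{ILLP}.

\begin{theorem}[Melrose--Taylor]\label{MT}
For $x$ near $x_0$ in $\widetilde\Omega$ and $I$ near $0$, there are smooth real functions $\psi(x,I)$, $\zeta(x,I)$ and classical symbols $p_0(x,I,\tau)$, $p_1(x,I,\tau)$ of order zero in $\tau$, with $p_0$ elliptic, such that:
\begin{enumerate}
\item $\zeta=I-r\alpha(x,I)$ with $\alpha>0$, and $p_1=0$ on $r=0$;
\item the equations $|\nabla\psi|^2+\zeta|\nabla\zeta|^2=1$ and $\nabla\psi\cdot\nabla\zeta=0$ hold where $\zeta\ge0$, and to infinite order on $r=0$;
\item if
\[
G=e^{i\tau\psi}\bigl(p_0\Ai(-\tau^{2/3}\zeta)+i\tau^{-1/3}p_1\Ai'(-\tau^{2/3}\zeta)\bigr),
\]
then $(\Delta+\tau^2)G$ has the same form, with symbols of order two whose homogeneous terms vanish where $\zeta\ge0$, and to infinite order on $r=0$.
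\end{enumerate}
\end{theorem}

On $r=0$ we have $\psi_r=0$ and $\psi_s^2=1-I\alpha^2$. Conjugating $G$ if necessary and subtracting a function of $I$ from $\psi$, we arrange that $\psi_s>0$ and $\psi(0,0,I)=0$. Then
\begin{equation}\label{psi}
\psi=s+I\,y(s)+r^2\psi_1(x,I)+I^2\psi_2(s,I),\qquad y(0)=0,\quad y'<0,
\end{equation}
with $\psi_1,\psi_2$ smooth. We identify a boundary point $(t,s)$ with the point $(w,y)=(s-t,y(s))$ of a model plane. The dual variables are $(\tau,\nu)$, and we set
\[
I=\nu/\tau,\qquad\omega=\nu\tau^{-1/3},\qquad\kappa=\tfrac43\omega^{3/2}\quad(\omega>0).
\]
Functions of $(\tau,\nu)$ also denote Fourier multipliers. All operators on the model plane are understood to contain a cutoff of order zero to $\{\tau\ge1,\ |I|\le I_0\}$, equal to one for $\tau\ge2$ and $|I|\le I_0/2$. We choose $\delta$ so that Theorem \ref{MT} holds on $B_{100\delta}$, and then $I_0\ll\delta^2$. For $r\ge0$ define
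\[
\mathscr Gb(t,x)=\frac1{4\pi^2}\iint e^{-it\tau}G(x,I,\tau)\,\widehat b(\tau,\nu)\,d\tau\,d\nu,\qquad \mathscr Kb=\mathscr Gb|_{t=0}.
\]
Then
\begin{equation}\label{trace}
\mathscr Gb|_{r=0}=J\Ai(-\omega)b,\qquad \p_r\mathscr Gb|_{r=0}=J_1\Ai'(-\omega)b+J_2\Ai(-\omega)b,
\end{equation}
where $J,J_1,J_2$ are Fourier integral operators with phase $\tau(\psi(0,s,I)-t)$. Their canonical transformation takes $\{\nu=0\}$ to $\Gamma$, in accordance with our identification. The operators $J$ and $J_1$ are elliptic there, of orders $0$ and $2/3$, and $J$ has amplitude $p_0$.

Write $\Ai(-\omega)=m(\omega)\sin(L(\omega)/2)$ in terms of the Airy modulus and phase \cite[\S9.8]{NIST}. The function $L$ increases from $0$ to $\infty$, and $m^2L'=2/\pi$. For $\omega\ge1/2$, $m$ is a positive elliptic symbol of order $-1/4$, and
\begin{equation}\label{ell}
L(\omega)=\ell(\kappa),\qquad\ell(\kappa)=\kappa+\frac\pi2-\frac5{18\kappa}+O(\kappa^{-3}),\qquad\ell'\approx1 .
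\end{equation}
The expansion may be differentiated. The zeros $\omega_k>2$ of $\Ai(-\omega)$ are given by $L(\omega_k)=2\pi k$, and $\kappa_k$ denotes the corresponding value of $\kappa$. Let $\vartheta(\omega)$ be smooth, zero for $\omega\le1$ and one for $\omega\ge2$. Poisson summation gives the Airy--Poisson formula
\begin{equation}\label{AP}
S:=\vartheta\sum_{n\in\mathbb Z}e^{inL}=\sum_{k\ge1}\frac{2\pi}{L'(\omega_k)}\,\delta_0(\omega-\omega_k).
\end{equation}

The next two statements are proved in the Appendix. Let $\mathcal V=\{|t|<3\delta,\ |s|<10\delta\}$. Let $\chi_1(t,x)$ be a product cutoff, equal to one on $[-4\delta,4\delta]\times B_{20\delta}$ and supported in $[-5\delta,5\delta]\times B_{30\delta}$.

\begin{lemma}\label{green}
Put $\mathscr D=-2i\,\mathscr Gm^{-1}e^{iL/2}S$. For $b\in C_c^\infty(\mathcal V)$, every smooth Dirichlet solution of $\Box u=0$, and every $K$,
\[
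(\p_ru,\chi_1Jb)_{r=0}=(u,\chi_1\p_t\mathscr Db)_{t=0}-(\p_tu,\chi_1\mathscr Db)_{t=0}+O\bigl(\|u\|_{L^2(|t|\le5\delta)}\|b\|_{H^{-K}}\bigr).
\]
\end{lemma}

\begin{proposition}\label{par}
There are a classical pseudodifferential operator $Q=q(y,D)$ of order $1/3$, with $q$ compactly supported in $y$, and a tangential operator $A$ of order zero, equal to the identity microlocally near $\Gamma\cap\{|t|\le2\delta,\ |s|\le4\delta\}$, with the following property. If
\[
W=\mathscr G\,\vartheta me^{iL/2}\,Q\,m^{-1}e^{-iL/2}\,S\,\mathscr K^*,
\]
then $f\mapsto A(\cos(tP)f-Wf)$ is continuous from $L^2(B_\delta\cap\Omega)$ to functions smooth up to the boundary.
\end{proposition}

\subsection{Parabolic rescaling}
Write $W=\sum W_{\lambda,\theta}$ by inserting next to $S$ a dyadic partition of unity into the regions $\tau\approx\lambda$, $I\approx\theta^2$. Only $\lambda^{-1/3}\lesssim\theta\lesssim I_0^{1/2}$ occur, and $W_{\lambda,\theta}f$ has time frequency of size $\approx\lambda$. Put
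\[
M=\lambda\theta^3\gtrsim1,\qquad N=\theta^{-1},\qquad R=1+\min\{N/M,\,M\}.
\]

We first absorb $Q$ into an amplitude. Fourier inversion in $y$ gives
\[
Q=\frac1{2\pi}\int e^{iy\eta}\,\widehat q(\eta,D)\,d\eta,
\]
where the symbol seminorms of $\widehat q(\eta,\cdot)$ decay rapidly in $\eta$. The range $|\eta|\ge\lambda^{1/4}$ is negligible. The factor $e^{iy\eta}$ shifts $\nu$ by $\eta$, so conjugation by $me^{iL/2}$ produces the multiplier
\[
\exp\int_\omega^{\omega+\eta\tau^{-1/3}}\Bigl(\frac{m'}m+\frac{iL'}2\Bigr).
\]
This is bounded. Since $\tau^{-1/3}L'\approx\theta$, its derivatives under $\tau\p_\tau$ and $\nu\p_\nu$ are bounded by powers of $\jp\eta$. Furthermore,
\[
G=\frac{\tau^{1/3}}{2\pi}\int e^{i\tau(\psi+\xi^3/3-\xi\zeta)}(p_0-\xi p_1)\,d\xi .
\]
Replacing $I$ by $I+\eta/\tau$ changes the phase by $\eta$ times a smooth function of $(x,\xi,I,\eta/\tau)$. Hence, after integration in $\eta$, the only effect of $\vartheta me^{iL/2}Qm^{-1}e^{-iL/2}$ is to replace the amplitude of $\mathscr G$ by $\lambda^{1/3}$ times an amplitude obeying the same symbol bounds on our dyadic region.

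Now rescale by
\[
r=\theta^2X,\quad y=\theta T,\quad w=\theta^3Y,\quad\xi=\theta\Xi,\quad\rho=\theta^3\tau,\quad\mu=\theta\nu,\quad E=\mu/\rho .
\]
In spacetime this means $y(s)=\theta T$ and $s-t=\theta^3Y$, so that $|T|\lesssim N$. We have $\rho\approx\mu\approx M$, $\omega=\mu\rho^{-1/3}$ and $\kappa=\frac43\mu^{3/2}\rho^{-1/2}$. By \eqref{psi}, the phase of $\mathscr G$ becomes $\rho\varphi$, where
\begin{equation}\label{phi}
\varphi=Y+ET+\tfrac13\Xi^3-\Xi(E-\alpha X)+\theta\mathcal E,\qquad\mathcal E=X^2\psi_1+E^2\psi_2 .
\end{equation}
Here $\alpha,\psi_1,\psi_2$ are smooth functions of $(\theta^2X,\theta T,\theta^2E)$.

Let $\Lambda$ be a large constant if $M\ge\lambda^\e$, and let $\Lambda=\lambda^\e$ otherwise. In both cases $\Lambda\lesssim N$. On $X\ge0$ we may cut off smoothly to $|\Xi|\lesssim\Lambda$ and $|X|\lesssim\Lambda^2$. The error is negligible, by integration by parts in $\Xi$. We are led to operators
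\[
\bG c(T,Y,X)=M^{1/2}\iiint e^{i\rho\varphi}\,a\Bigl(T,X,\Xi,\frac\rho M,\frac\mu M\Bigr)\,\widehat c(\rho,\mu)\,d\Xi\,d\rho\,d\mu,
\]
where $a$ has bounded derivatives and is supported in this region, with $\rho\approx\mu\approx M$ and $\kappa\ge1$.

The surface $t=0$ is the graph $T=T(Y):=y(\theta^3Y)/\theta$, all of whose derivatives are $O(\theta^2)$. Let $\bK$ be the restriction to this graph of an operator of the form $\bG$, with a possibly different amplitude. The dyadic pieces of $\mathscr G$ and $\mathscr K$ are $M^{-1/6}\bG$ and $M^{-1/6}\bK$. Also
\[
dx\approx\theta^5dX\,dY,\qquad dt\,dx\approx\theta^6dT\,dX\,dY,\qquad dw\,dy=\theta^4dY\,dT.
\]
Thus the piece of $\mathscr K^*$ is $\theta M^{-1/6}\bK^*$. Since $\lambda^{1/3}\theta M^{-1/3}=1$, we obtain $W_{\lambda,\theta}=\bG S\bK^*$ up to a negligible error.

\begin{theoreme}\label{th2}
In the rescaled variables,
\begin{align}
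\|\bG S\bK^*F\|_4&\lessapprox(NR)^{1/4}\|F\|_4,\label{L4}\\
\|\bG S\bK^*F\|_\infty&\lessapprox(MNR)^{1/2}\|F\|_\infty.\label{Linf}
\end{align}
\end{theoreme}

\begin{proof}[Proof of the upper bound in Theorem \ref{th1}]
Interpolate and undo the rescaling, which removes the factor $N^{1/p}$. This gives
\[
\|W_{\lambda,\theta}\|_{L^p\to L^p}\lessapprox R^{\frac1p}(MNR)^{\frac12-\frac2p}.
\]
We have $R^2\lesssim N$, $R\lesssim M$ and $\lambda=MN^3$. Therefore $MN\lesssim\lambda R^{-4}$ and $1\le R\lesssim\lambda^{1/7}$, whence
\[
\|W_{\lambda,\theta}\|_{L^p\to L^p}\lessapprox\lambda^{\frac12-\frac2p}R^{\frac7p-\frac32}\lesssim\lambda^{\sigma(p)}.
\]
There are $O(\log\lambda)$ values of $\theta$. The operator $A$ is bounded on $L^p$ and preserves the size of the time frequency up to negligible errors. So \eqref{dy} follows from Proposition \ref{par}.
\end{proof}

We make one more reduction. The $n$th term of $\bG S\bK^*$ has phase $\rho(\varphi-\varphi')+nL$, where the prime refers to the input variables. Since $\p_\mu L\approx1$, integration by parts in $\mu$ discards the terms $|n|\ge CN$; note that $MN\gtrsim\lambda^{1/3}$. Integration by parts in $\rho$ then shows that the kernel is negligible, with rapid decay, for $|Y-Y'|\ge CN\Lambda^3$. It is thus enough to prove Theorem \ref{th2} for $F$ supported in a $Y$-interval of length $N$. The multiplier $S$ commutes with translations, so after translating $T$ we may assume that
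\begin{equation}\label{loc}
|T(Y)|\lesssim1\quad\text{on the support of }F.
\end{equation}
The output is still confined to $|T|\lesssim N$.

\section{Comparison with the translation invariant model}\label{s3}

The operators $\bG$ and $\bK^*$ describe the wave between two reflections. On $L^4$ the operator $\bK^*$ can lose a power of $M$. To avoid this loss we introduce an auxiliary variable $Z$ and the group
\[
U(Z)=e^{iZ\kappa(D)} .
\]

\begin{lemma}\label{unit}
Let $c$ have spectrum in $\rho\approx\mu\approx M$. Let $\mathcal I$ be an interval and $\mathcal I^+$ its $C\Lambda$-neighbourhood. Then, with errors negligible relative to $\sup_T\|c\|_{L^2_Y}$,
\begin{align}
\|\bG c\|_{L^4(T\in\mathcal I)}&\lessapprox\|U(Z)c\|_{L^4(T\in\mathcal I^+)}\quad\text{for each }|Z|\le1,\label{a}\\
\|\bG c\|_{L^\infty(T\in\mathcal I)}&\lessapprox M^{1/2}\sup_\gamma\|\chi_\gamma(D)c\|_{L^\infty(T\in\mathcal I^+)}.\label{b}
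\end{align}
If $F$ satisfies \eqref{loc}, then
\begin{align}
\|\jp Z^6U(Z)\bK^*F\|_{L^4(|T|\le1,\ (Y,Z)\in\R^2)}&\lessapprox\|F\|_4,\label{c}\\
\sup_\gamma\|\chi_\gamma(D)\bK^*F\|_\infty&\lessapprox\|F\|_\infty.\label{d}
\end{align}
Moreover, $\chi_\gamma(D)\bK^*F$ is negligible, with rapid decay, for $|T|\ge C\Lambda$.
\end{lemma}

\begin{proof}
Integration by parts in $\mu$ and $\rho$ shows that, up to negligible and rapidly decaying tails, $\bG U(-Z)$ and $U(Z)\bK^*$ displace $T$ by $O(\Lambda+|Z|)$ and $Y$ by $O(\Lambda^3+|Z|)$. This remains true with $\chi_\gamma(D)$ inserted, which proves the last assertion. Since $\p_\mu\kappa\approx1$, the same argument discards the range $|Z|\ge C\Lambda$ in \eqref{c}.

If $M<\lambda^\e$, the kernels are bounded by $\lambda^{C\e}$, and all four estimates follow from Schur's test. Assume that $M\ge\lambda^\e$, so that $\Lambda$ is a constant. By the displacement bounds we may localize input and output to sets of bounded diameter, and translate these to the origin in $(T,Y)$.

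First set $\theta=0$ in the translated phase \eqref{phi}, so that $\alpha$ is a positive constant. The kernel of $\bG$ has phase $\rho(\varphi-Y'-ET')$, whose critical set is
\[
E=\Xi^2+\alpha X,\qquad T'=T-\Xi,\qquad Y'=Y+\tfrac13\Xi^3+\alpha\Xi X .
\]
The output covector is
\[
\rho\bigl(dY+\alpha\Xi\,dX+(\Xi^2+\alpha X)\,dT\bigr).
\]
For fixed $T$, the map $(Y,X;\rho,\rho\alpha\Xi)\mapsto(Y',T';\rho,\rho E)$ is a diffeomorphism, because $\Xi=T-T'$ and $X=(E-\Xi^2)/\alpha$. Over each point the output covectors form the cone over a parabola. So $\bG$ has cinematic curvature, and the factor $M^{1/2}$ gives it order zero at fixed $T$. Likewise $\bK$ has order zero and is associated with a canonical graph.

Composing $\bG$ on the right with $U(-Z)$ preserves these properties. The operator $F\mapsto U(Z)\bK^*F$, with output variables $(Y,T,Z)$, also has cinematic curvature. Indeed, it is associated with a canonical graph for each $Z$, and its cone is the graph of $\kappa(\rho,\mu)$, whose Hessian has rank one.

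The translated phases depend smoothly on $\theta$, including $\theta=0$, and on the base point $s$, which ranges over a compact set. The amplitudes form a bounded family of symbols. If $I_0$ is small, all these properties therefore hold uniformly for the values of $\theta$ that occur. Theorem \ref{LS} with $p=4$ gives \eqref{a} and \eqref{c}. Lemma \ref{inv} gives \eqref{d}, since $\chi_\gamma(D)$ is uniformly bounded on $L^\infty$. Applying Lemma \ref{inv} to $\bG$ at fixed $T$ and summing over the $O(M^{1/2})$ output sectors gives \eqref{b}.
\end{proof}

\section{$L^4$ estimate via almost periodicity}\label{s4}

We now regard $T$ as time and $(Y,Z)$ as space. Solving $\kappa=\frac43\mu^{3/2}\rho^{-1/2}$ for $\mu$ gives
\[
\mu(\rho,\kappa)=(3\kappa/4)^{2/3}\rho^{1/3},
\]
which is homogeneous of degree one with Hessian of rank one. If $\ell$ were affine, $S$ would produce waves whose modulus is periodic in $Z$. The factor $R$ below is the cost of the term $5/(18\kappa)$ in \eqref{ell}.

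\begin{proposition}\label{model}
Let $h(Y,Z)$ have spectrum in $\rho\approx\kappa\approx M$, $\kappa\ge1$, and put
\[
v(T)=\sum_{n\in\mathbb Z}e^{in\ell(D_Z)}e^{iT\mu(D_Y,D_Z)}h .
\]
Then
\[
\int_{|T|\le CN}\int_{|Z|\le1}\int_\R|v|^4\,dY\,dZ\,dT\lessapprox NR\,\|\jp Z^6h\|_4^4 .
\]
\end{proposition}

\begin{proof}
Dilate by $N$ and apply Theorem \ref{LS} at frequency $MN$. For $|T|\le CN$, the frequency localized kernel of $e^{iT\mu(D)}$ decays rapidly outside a ball of radius $O(N)$. Summing over squares of side $N$, we obtain
\begin{equation}\label{flat}
\int_{|T|\le CN}\iint|e^{iT\mu(D)}H|^4\varpi_N\,dY\,dZ\,dT\lessapprox N\iint|H|^4\varpi_N\,dY\,dZ
\end{equation}
for every $H$ with spectrum in $\rho\approx\kappa\approx M$. By the Marcinkiewicz--Zygmund theorem, \eqref{flat} also holds for $\ell^2$-valued $H$. Poisson summation gives
\begin{equation}\label{modes}
v=\sum_{k\approx M}\frac{e^{i\kappa_kZ}}{\ell'(\kappa_k)}\,v^k(T,Y),\qquad v^k=e^{iT\mu(D_Y,\kappa_k)}h^k,\qquad h^k=\int e^{-i\kappa_kZ}h\,dZ .
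\end{equation}

\emph{Case 1: $N\ge M^2$.} Here $R\approx M$. The numbers $\kappa_k$ are uniformly separated, and there are $O(M)$ of them. Combining the $L^2$ and $L^\infty$ bounds for the sum in \eqref{modes} gives
\[
\int_{|Z|\le1}|v|^4\,dZ\lesssim M\Bigl(\sum_k|v^k|^2\Bigr)^2 .
\]
Apply \eqref{flat} to the sequence $H=(h^k(Y)e^{i\kappa_kZ})_k$. The integrals in $Z$ cancel, and we get
\[
\int_{|T|\le CN}\int\Bigl(\sum_k|v^k|^2\Bigr)^2dY\,dT\lessapprox N\int\Bigl(\sum_k|h^k|^2\Bigr)^2dY .
\]
By Sobolev's inequality in $\kappa$, Plancherel's theorem and the Cauchy--Schwarz inequality,
\[
\sum_k|h^k(Y)|^2\lesssim\int\jp Z^2|h|^2\,dZ\lesssim\Bigl(\int\jp Z^6|h|^4\,dZ\Bigr)^{1/2}.
\]
This proves the proposition in Case 1.

\emph{Case 2: $N<M^2$.} Here $R=1+N/M$. Take a smooth partition of unity $\{\beta_j(\kappa)\}$ into $O(R^{1/2})$ intervals of length $\approx B:=MR^{-1/2}\gtrsim1$. Put $h_j=\beta_j(D_Z)h$ and $v_j=\beta_j(D_Z)v$. Interpolation between $L^2$ orthogonality and the trivial $L^\infty$ bounds gives
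\begin{equation}\label{dec}
\int_{|Z|\le1}|v|^4\,dZ\lesssim R\sum_j\int|v_j|^4\varpi_1\,dZ,\qquad
\sum_j\|\jp Z^6h_j\|_4^4\lesssim\|\jp Z^6h\|_4^4 .
\end{equation}
The weights are harmless because $B\gtrsim1$.

Fix $j$. Let $\widetilde\beta_j$ be a slightly larger bump, equal to one on the support of $\beta_j$. Let $a_j\approx1$ be the value of $\ell'$ at its centre, and let $\mathcal K_n$ be the inverse Fourier transform of $e^{in\ell}\widetilde\beta_j$. By \eqref{ell}, for $d\ge2$ we have $NB^d|\ell^{(d)}|\lesssim NB^2M^{-3}\lesssim1$. Hence, for every $K$,
\begin{equation}\label{Kn}
|\mathcal K_n(Z)|\lesssim_K\jp{n/N}^KB\,\jp{B(Z+na_j)}^{-K}.
\end{equation}
Nonstationary phase also gives $|\mathcal K_n(Z)|\lesssim|n|^{-4}$ when $|n|\ge C\jp Z$. Using \eqref{Kn} with $K=4$ for the other $n$, we find
\[
\int_z^{z+1}\sum_n|\mathcal K_n(Z)|\,dZ\lesssim\jp{z/N}^4 .
\]
Now $v_j(0)=\sum_n\mathcal K_n*_Zh_j$. Young's inequality on unit intervals gives
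\[
\|v_j(0)\|_{L^4(\R\times[z,z+1])}\lesssim\jp{z/N}^4\|\jp Z^6h_j\|_4,
\]
and consequently
\begin{equation}\label{init}
\iint|v_j(0)|^4\varpi_N\,dY\,dZ\lesssim N\|\jp Z^6h_j\|_4^4 .
\end{equation}

On the other hand, $e^{in\ell(\kappa_k)}=1$, so $v_j=\mathcal K_n*_Zv_j$ for every $n$. For $0\le n\le N$, \eqref{Kn} and H\"older's inequality yield
\[
\int|v_j|^4\varpi_1\,dZ\lesssim\int|v_j|^4\jp{Z-na_j}^{-20}\,dZ .
\]
Averaging over these $n$ gives $\int|v_j|^4\varpi_1\,dZ\lesssim N^{-1}\int|v_j|^4\varpi_N\,dZ$. With \eqref{flat} and \eqref{init}, this implies
\[
\int_{|T|\le CN}\iint|v_j|^4\varpi_1\,dY\,dZ\,dT\lessapprox N\|\jp Z^6h_j\|_4^4 .
\]
Summing in $j$ by \eqref{dec} finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{L4}]
Let $V(T,Y,Z)=U(Z)\bK^*F$. By \eqref{c} there is $T_*\in[-1,1]$ such that $h=V(T_*,\cdot,\cdot)$ satisfies $\|\jp Z^6h\|_4\lessapprox\|F\|_4$. The spectrum of $V$ lies on the cone $\mu=\mu(\rho,\kappa)$, so $V(T)=e^{i(T-T_*)\mu(D)}h$. Therefore $U(Z)S\bK^*F=v(T-T_*)$, with $v$ as in Proposition \ref{model}. Apply \eqref{a} to $c=S\bK^*F$, take fourth powers, average over $|Z|\le1$, and use the proposition.
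\end{proof}

\section{$L^\infty$ estimate via angular decomposition}\label{s5}

Let $\widetilde\chi_\gamma$ be a slight enlargement of $\chi_\gamma$ within the region $\rho\approx\mu\approx M$, and let $\mathcal S_\gamma(Y,T)$ be the convolution kernel of $\widetilde\chi_\gamma S$.

\begin{lemma}\label{strip}
For $|T_1|\lesssim N$,
\[
\int_{T_1}^{T_1+1}\int|\mathcal S_\gamma|\,dY\,dT\lesssim(NR)^{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose first that $N<M^2$. The terms $|n|\ge CN$ of $S$ are negligible, by integration by parts in $\mu$. Split $\vartheta\widetilde\chi_\gamma$ into $O((NR)^{1/2})$ bumps of aperture $(MN)^{-1/2}$ and radial length $MR^{-1/2}$.

Fix one bump and let $|n|\le CN$. After subtracting its affine part, $nL$ has bounded derivatives at the scales of the bump. For $n\kappa$ this follows from homogeneity and the choice of aperture. For $n(L-\kappa)$ it follows from \eqref{ell} and $NM^{-3}\cdot M^2R^{-1}\lesssim1$. So the kernel of the bump times $e^{inL}$ is bounded by $\Psi((Y,T)+n\nabla L)$, where $\nabla L$ is evaluated at the centre, $\Psi$ does not depend on $n$, and $\|\Psi\|_1\lesssim1$. Since $\p_\mu L\approx1$, the sum of these translates has integral $O(1)$ over the strip. Summing over the bumps proves the claim.

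Suppose next that $N\ge M^2$. By \eqref{AP},
\[
\mathcal S_\gamma=\frac1{2\pi}\sum_k\int e^{i(Y\rho+T\omega_k\rho^{1/3})}\,\frac{\widetilde\chi_\gamma}{\p_\mu L}(\rho,\omega_k\rho^{1/3})\,d\rho .
\]
For each $\rho$ there are $O(M^{1/2})$ terms, and their frequencies $\omega_k\rho^{1/3}$ are uniformly separated. Hence the $L^2$ norm of $\mathcal S_\gamma$ on the strip is $O(M^{3/4})$.

The derivative of the phase in $\rho$ is $Y+TE/3$, where $E=E_\gamma+O(M^{-1/2})$, and the amplitude varies at scale $M^{1/2}$. Thus $\mathcal S_\gamma$ is negligible, with rapid decay, outside $|Y+TE_\gamma/3|\lesssim NM^{-1/2}$. The Cauchy--Schwarz inequality gives the bound $M^{3/4}(NM^{-1/2})^{1/2}\approx(NR)^{1/2}$.
\end{proof}

\begin{proof}[Proof of \eqref{Linf}]
We have $\chi_\gamma(D)S\bK^*F=\mathcal S_\gamma*\chi_\gamma(D)\bK^*F$. By Lemma \ref{unit}, the second factor is $\lessapprox\|F\|_\infty$ and is concentrated in $|T|\lesssim\Lambda$. By Lemma \ref{strip}, the convolution is $\lessapprox(NR)^{1/2}\|F\|_\infty$ for $|T|\lesssim N$. Now apply \eqref{b}.
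\end{proof}

This completes the proof of Theorem \ref{th2}.

\section{Necessity via an exponential sum}\label{s6}

The condition $\sigma\ge\frac12-\frac2p$ follows from the classical example of a wave focusing at an interior point \cite{So}, which does not meet the boundary in short time. We prove that $\sigma\ge\frac27-\frac1p$ is necessary for every $2<p<\infty$. We may assume that $t_0\le\delta$. Constants in this section may depend on $t_0$.

Let $M$ be large and take
\[
\lambda=M^7,\qquad\theta=M^{-2},\qquad N=M^2,\qquad\mathfrak a=\theta^5M^2=M^{-8}.
\]
Define $b$ in the rescaled variables by $\widehat b=a_0(\rho/M,\mu/M)$, where $a_0\ge0$ is a nonzero bump supported near $(1,1)$. Put
\[
u_*=i\lambda^{-1}\p_t\mathscr Db,\qquad c=e^{iL/2}Sb .
\]
We omit negligible errors from now on. Since $m^{-1}$ is a symbol of size $M^{1/6}$, we have $u_*=\bG c$ for a suitable amplitude.

The function $\mathscr Db$ vanishes on the boundary by \eqref{trace}, and it solves the wave equation by Theorem \ref{MT}. It is concentrated in $|X|\lesssim1$, $|Y|\lesssim N$, that is, in $r+|s-t|\lesssim\theta^2$. By energy estimates, for $|t|\le\delta$ it agrees with an exact Dirichlet solution on $\Omega$. Choose $\beta$ real and equal to one near $[1/2,2]$. Then $\beta(-D_t/\lambda)$ fixes $\mathscr Db$, so for $|t|\le\delta/2$
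\begin{equation}\label{exact}
u_*=\lambda^{-1}P\mathscr Db,\qquad u_*(t)=e^{-itP}\beta(P/\lambda)u_*(0).
\end{equation}
We shall show that $u_*$ focuses at $t=0$, but at some earlier time is spread over an area $\mathfrak a$.

\begin{lemma}\label{spread}
There is $t_1\in[-t_0/2,-t_0/4]$ such that $\mathfrak a^{1/p'}\lessapprox\|u_*(t_1)\|_{L^{p'}(\Omega)}$.
\end{lemma}

\begin{proof}
By H\"older's inequality it suffices to find $t_1$ with
\begin{equation}\label{24}
\|u_*(t_1)\|_2^2\gtrsim\mathfrak a,\qquad\|u_*(t_1)\|_4^4\lessapprox\mathfrak a .
\end{equation}
By \eqref{AP}, $u_*(0)$ is a constant multiple of
\[
\sum_k\int\frac\rho M\,\frac{a_0}{\p_\mu L}\,\frac{(-1)^kG}{m(\omega_k)}\,d\rho,\qquad\mu=\omega_k\rho^{1/3}.
\]
Take $|Y|\le c_0/M$ and $c_0\le MX\le2c_0$, with $c_0$ a small constant. There $\tau\psi=O(c_0)$, the symbol $p_0$ is nearly constant, and the term containing $p_1$ contributes $O(\theta)$ to $G/m$. Moreover $-\tau^{2/3}\zeta=-\omega_k+z$ with $z\approx c_0M^{-1/3}$, so
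\[
(-1)^{k+1}\Ai(-\omega_k+z)/m(\omega_k)\approx zL'(\omega_k)\approx c_0 .
\]
All terms thus have nearly the same argument. It follows that $|u_*(0)|\gtrsim M^2$ on a set of area $\approx\theta^5M^{-2}$. Conservation of the $L^2$ norm gives the first bound in \eqref{24} for every $t_1$ in question.

Next we claim that
\begin{equation}\label{sup}
|c(Y,T)|\lesssim1\quad\text{for }|T|\approx N .
\end{equation}
For a bump $a_1$ with uniform bounds,
\[
c=\sum_{k\approx M}(-1)^k\int e^{i(Y\rho+T\omega_k\rho^{1/3})}a_1(\rho/M,\kappa_k/M)\,d\rho .
\]
This is negligible, with rapid decay in $Y$, unless $-Y/T\approx1$. In that case the critical point is $\rho_k=(-T\omega_k/(3Y))^{3/2}$. The critical value is $-2Y\rho_k=\Theta\kappa_k$, where $\Theta=\Theta(Y,T)$ does not depend on $k$ and $|\Theta|\approx N$. Stationary phase with parameter $MN$ gives
\[
c=M(MN)^{-1/2}\sum_{k\approx M}e^{i(\Theta\kappa_k+\pi k)}a_2(\kappa_k/M),
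\]
where $a_2$ and $a_2'$ are bounded uniformly in $(Y,T)$.

Since $\kappa_k=\ell^{-1}(2\pi k)$, \eqref{ell} shows that the second derivative of the phase in $k$ has size $\approx NM^{-3}=M^{-1}$. By van der Corput's second derivative test and summation by parts, the sum is $O(M^{1/2})$. As $M(MN)^{-1/2}=M^{-1/2}$, this proves \eqref{sup}.

For $t\in[-t_0/2,-t_0/4]$, the wave $u_*$ is concentrated where $|T|\approx N$. By \eqref{a} with $Z=0$ and by \eqref{sup},
\[
\int_{-t_0/2}^{-t_0/4}\|u_*(t)\|_4^4\,dt\lessapprox\theta^6\int_{|T|\approx N}\int|c|^4\,dY\,dT\lesssim\theta^6N^2=\mathfrak a .
\]
So the second bound in \eqref{24} holds for some $t_1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{th1}]
Assume \eqref{main}. Choose $f$ with $\|f\|_p=1$ and $(f,u_*(t_1))=\|u_*(t_1)\|_{p'}$, and let $u=e^{-i(t-t_1)P}\beta(P/\lambda)f$. Then $\|u\|_{L^p(|t|\le t_0/4)}\lesssim\lambda^\sigma$. Since $b$ is negligible outside any fixed neighbourhood of $(w,y)=0$, Lemma \ref{green} applies. Together with \eqref{exact} it gives
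\begin{equation}\label{pair}
|(\p_ru,\chi_1Jb)_{r=0}|=2\lambda\|u_*(t_1)\|_{p'} .
\end{equation}

The phase of $J$ is $\rho Y+\mu T+\rho\theta\mathcal E$, and $\rho\theta\approx M^{-1}$. Hence $Jb=M^2\Psi(MY,MT,s)$, where $\Psi$ and its $s$-derivatives are uniformly Schwartz in the first two variables. Let $\Phi$ be $Jb$ multiplied by a bump in $MX$ equal to one at $0$, and by a fixed cutoff in $(t,s)$ equal to one near $0$ and supported in $|t|,|s|<t_0/4$.

Acting on $\Phi$, the operators $\p_t$ and $\p_s$ cost $\lambda$, while $\p_t+\p_s$ costs $\lambda\theta^2$ and $\p_r$ costs $\lambda\theta$. We have
\[
\Box=(\p_t-\p_s)(\p_t+\p_s)-\p_r^2+O(r)\p_s^2+\text{first order terms},
\]
and $r\lesssim\theta^2$ on the support of $\Phi$. Therefore
\[
\|\Box\Phi\|_{p'}\lesssim(\lambda\theta)^2M^2(\theta^6M^{-3})^{1/p'}=M^{12-15/p'} .
\]
By Green's formula, the left side of \eqref{pair} equals $|(u,\Box\Phi)|$. Lemma \ref{spread} now gives
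\[
M^{7-8/p'}\lessapprox\lambda^\sigma M^{12-15/p'} .
\]
Thus $\lambda^{\frac27-\frac1p}=M^{2-7/p}\lessapprox\lambda^\sigma$. Let $M\to\infty$ and then $\e\to0$.
\end{proof}

\section{Appendix}

We prove Lemma \ref{green} and Proposition \ref{par}. We first construct forward and backward solutions of the boundary value problem, in the manner of \cite{Es,MT}. Put
\[
H_\pm=\frac{1-\vartheta}{\Ai(-\omega)}\mp\frac{2i\vartheta}m\sum_{\pm(n+\frac12)>0}e^{i(n+\frac12)L},\qquad\mathscr D_\pm=\mathscr GH_\pm .
\]
The sums converge as distributions. They telescope on multiplication by $\Ai(-\omega)$, so that $\Ai(-\omega)H_\pm=1$. Hence, for compactly supported $b$,
\[
\mathscr D_\pm b|_{r=0}=Jb,\qquad\mathscr D_+-\mathscr D_-=\mathscr D .
\]

For $\omega\le2$ and $z=\tau^{2/3}r\alpha\ge0$ we have
\begin{equation}\label{ratio}
\frac{\Ai(-\omega+z)}{\Ai(-\omega)}=\exp\int_{-\omega}^{-\omega+z}\frac{\Ai'}{\Ai}\lesssim e^{-z}.
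\end{equation}
On $[-2,\infty)$ the function $\Ai'/\Ai$ is a symbol of order $1/2$. So $(1-\vartheta)G/\Ai(-\omega)$ is $e^{i\tau\psi}$ times a polynomially bounded amplitude, which gains at least $\tau^{-1/3}$ under each of $\p_\tau$ and $\p_\nu$. In particular $\mathscr D_\pm$ is well defined on $r\ge0$.

The operators $\Box\mathscr D_\pm$ are smoothing up to $r=0$. For the first term of $H_\pm$ this follows from \eqref{ratio} and the flatness on $r=0$ in Theorem \ref{MT}(3). For the second it follows from the vanishing on $\zeta\ge0$ and the decay of $\Ai$.

\begin{lemma}\label{causal}
Let the input point $(w',y')$ correspond to a boundary point $(t',s')$ in our chart. The kernel of $\mathscr D_\pm$ is smooth, up to $r=0$, unless $(t,r,s)$ is within $CI_0^{1/2}$ of the half ray $\{(t'+a,0,s'+a):\pm a\ge0\}$.
\end{lemma}

\begin{proof}
For $r\ge CI_0$, use the decay of $\Ai$ and \eqref{ratio}. Let $r\lesssim I_0$. In the terms containing $\vartheta$, write $G$ as an integral in $\xi$, which may be restricted to $|\xi|\le2I_0^{1/2}$.

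The vector field $\p_\tau+\frac I3\p_\nu$ annihilates $\omega$, and hence $H_\pm$. Applied to the phase it gives $s-t-w'+O(I_0)$. Integration by parts therefore gives smoothness when $|s-t-w'|\ge CI_0^{1/2}$.

The $\nu$-derivative of the phase of the $n$th term is
\[
y(s)-y'+(n+\tfrac12)\tau^{-1/3}L'(\omega)+O(I_0^{1/2}).
\]
If $\pm(y(s)-y')\ge CI_0^{1/2}$, the two main terms have the same sign. Each integration by parts in $\nu$ then gains $\tau^{-1/3}(I_0^{1/2}+|n|\tau^{-1/3})^{-1}$, which gives smoothness and summability in $n$. The first term of $H_\pm$ is treated in the same way, with the term in $L'$ absent. Since $y(s)$ is decreasing, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{green}]
By Lemma \ref{causal}, $\Box(\chi_1\mathscr D_-b)$ is $O(\|b\|_{H^{-K}})$ on $t\ge0$, and so is $\Box(\chi_1\mathscr D_+b)$ on $t\le0$. Up to the stated error, Green's formula on $\{\pm t>0\}\times\Omega$ gives
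\[
(\p_ru,\chi_1Jb)_{r=0,\ \pm t>0}=\pm(\p_tu,\chi_1\mathscr D_\mp b)_{t=0}\mp(u,\chi_1\p_t\mathscr D_\mp b)_{t=0}.
\]
Add the two identities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{par}]
Let $u=\cos(tP)f$, with $f\in L^2$ supported in $B_\delta$. We write $\equiv$ when the difference is regular at every point of $\Gamma$ over $\mathcal V$. On the model plane the same symbol refers to $\{\nu=0,\ \tau>0\}$ over $\mathcal V$.

We use propagation of singularities in the following form \cite{MS}, \cite[Theorem 24.5.3]{Ho}. Suppose that $\Box v$ is smooth up to the boundary and that the Dirichlet trace of $v$ is microlocally smooth along a segment of a gliding ray. If $v$ is regular at one point of the segment, then it is regular at all of them.

\emph{Step 1: $u$ is a sum of modes.} Let $\chi_2(t)$ be smooth, zero for $t\le-5\delta$ and one for $t\ge-4\delta$. Let $v$ be the forward solution on $\widetilde\Omega$ of
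\[
\Box v=[\p_t^2,\chi_2](\mathbf1_\Omega u).
\]
The right side is $L^2$ in $r$ with values in distributions, so $v$ has a trace on $r=0$. By strict convexity, a short geodesic tangent to $\p\Omega$ lies outside $\Omega$ except at the point of tangency. Hence $v$ is regular at the points of $\Gamma$ with $-4\delta<t<10\delta$.

For $|t|<10\delta$, the singularities of $v|_{r=0}$ on $\Gamma$ therefore lie over the compact set $\{-5\delta\le t\le-4\delta,\ |s|\le8\delta\}$. As $J$ is elliptic, there is a distribution $b$, supported in a small neighbourhood of this set, such that $Jb-v|_{r=0}$ is microlocally smooth on $\Gamma$ for $|t|<10\delta$, $|s|<50\delta$.

Consider $v-\chi_2u-\mathscr D_+b$. It solves the wave equation in $r>0$ modulo a function smooth up to $r=0$, and its trace is microlocally smooth on this part of $\Gamma$. By Lemma \ref{causal} it is smooth for $t<-6\delta$. Propagation of singularities shows that it is $\equiv0$. Also $v\equiv0$, and $\mathscr D_-b\equiv0$ by Lemma \ref{causal}. Thus
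\[
u\equiv\mathscr Gc,\qquad c=-(H_+-H_-)b,
\]
where $\widehat c$ is a measure on the curves $\omega=\omega_k$. On these curves $\Ai(-\omega)=0$ and $\Ai'(-\omega)=-(\pi m)^{-1}e^{-iL/2}$. With $d=\Ai'(-\omega)c$, \eqref{trace} gives
\begin{equation}\label{ud}
u\equiv-\pi\,\mathscr G\vartheta me^{iL/2}d,\qquad\p_ru|_{r=0}\equiv J_1d .
\end{equation}

\emph{Step 2: the coefficients.} Apply Lemma \ref{green}, first for $f$ smooth and compactly supported in the interior, and then by density. Since $\p_tu(0)=0$ and $S$ is real, we obtain
\[
J^*(\chi_1\p_ru|_{r=0})\equiv-2\tau m^{-1}e^{-iL/2}S\mathscr K^*f .
\]
Over $\mathcal V$, the operator $J^*\chi_1J_1$ is pseudodifferential of order $2/3$ and elliptic near $\nu=0$. Its symbol there does not depend on $w$, because $J$ and $J_1$ intertwine translations in $w$ and $t$. Composing with a parametrix and using \eqref{ud}, we get
\begin{equation}\label{dQ}
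-\pi d\equiv Q\,m^{-1}e^{-iL/2}S\mathscr K^*f,
\end{equation}
where $Q$ has the required form and does not depend on $f$.

The operator $\mathscr G\vartheta me^{iL/2}$ preserves the relation $\equiv$. To see this, split it at $I\approx I_1$, with $I_1$ arbitrarily small. The part with $I\gtrsim I_1$ has tangential frequencies away from $\Gamma$ when $r$ is small, because $\psi_s^2=1-I\alpha^2$ and $\zeta_s=0$ on $r=0$. For the other part, the integrations by parts in Lemma \ref{causal} apply with the single term $n=0$. They show that its kernel is smooth, and rapidly decreasing in $(w',y')$, when $(t,x)$ is at distance at least $CI_1^{1/2}$ from the input point. Now take $I_1$ small relative to a conic neighbourhood in which the input is regular.

It follows from \eqref{ud} and \eqref{dQ} that $u\equiv Wf$.

\emph{Step 3: uniformity.} Choose tangential cutoffs $A_j$, equal to the identity microlocally near $\Gamma\cap\{|t|\le2\delta,\ |s|\le4\delta\}$, whose microsupports shrink to this set, in $r$ as well. Let $\mathcal X_j$ be the space of $f\in L^2(B_\delta\cap\Omega)$ for which $A_j(\cos(tP)f-Wf)$ is smooth up to the boundary. With the graph topology it is a Fr\'echet space. By Step 2, the union of the $\mathcal X_j$ is $L^2(B_\delta\cap\Omega)$. By Baire's theorem and the open mapping theorem, some $\mathcal X_j$ equals $L^2(B_\delta\cap\Omega)$, with the same topology. Take $A=A_j$.
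\end{proof}

\end{document}
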